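\documentclass[10pt,twoside]{amsart}

\title[At most $20^n$ triangulations]
{An upper bound of $20^n$ on the\\ number of triangulations of a planar point set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bigO}{\operatorname{O}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\begin{abstract}
We prove that $n$ points in the plane have at most $20^n$ straight-edge
triangulations. The best bound known so far was $\bigO(27.28^n)$. The proof
also lowers the bound on the number of plane graphs from $\bigO(162.23^n)$ to
$83^n$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $A$ be a finite set of points in the plane, not all on a line. A
\emph{plane graph} on $A$ is a set of non-crossing segments spanned by $A$, and
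a \emph{triangulation} of $A$ is a face-to-face subdivision of $\conv(A)$ into
triangles that uses every point of $A$, and no other, as a vertex. We show that
$n$ points never have more than $20^n$ triangulations.

The first exponential bound is due to Ajtai, Chv\'atal, Newborn and Szemer\'edi
\cite{ACNS}. After the improvements in \cite{Sm}, \cite{Se} and \cite{DS},
Santos and Seidel \cite{SaSe} obtained $59^v\,7^b/\binom{v+b+6}{6}$ for a set
with $v$ points in the interior of its convex hull and $b$ on the boundary.
The base $59$ was reduced to $43$ by Sharir and Welzl \cite{SW}, to $30$ by
Sharir and Sheffer \cite{SS11}, and recently to $300/11=27.27\ldots$ by
Gabrielsson, Sheffer and Sober\'on \cite{GSS}. Our result is:

\begin{theorem}
\label{thm:main}
A planar point set with $v$ interior points and $b$ boundary points has at most
$$
20^v\cdot 6^b
$$
triangulations.
\end{theorem}

As in \cite{SaSe}, we delete a point and describe the ways of reinserting it by
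binary trees. As in \cite{GSS}, constrained Delaunay triangulations make these
trees canonical, and as in \cite{SS13} we work with all plane graphs and with
the points visible from the deleted one. The induction, however, is not on the
number of triangulations but on a polynomial $h_A(y)$, which counts them by
their number of non-Delaunay edges and which also appears in \cite{MSTW}. The
gain comes from the fact that $h_A$ does not depend on which version of the
Delaunay condition is used. A version adapted to a sweep of the plane gives a
linear constraint on visibility in addition to Euler's formula, and a version
adapted to the deleted point lets us read that constraint off the trees.

Section \ref{sec:main} contains the proof. Its only computations are
evaluations of elementary functions at finitely many points. Section
\ref{sec:review} gives the consequences for other plane graphs and compares
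them with what is known. We do not determine the true growth rate: the best
construction has $\Omega(9.08^n)$ triangulations \cite{RuW}.

\section{Proof of the upper bound}
\label{sec:main}

A small perturbation that keeps the boundary points on the boundary destroys no
triangulation. So we assume that no three points of $A$ are collinear and that
no two have the same abscissa. We put $n=v+b$, and write $m=3v+2b-3$ for the
number of edges of a triangulation. Logarithms are natural.

A \emph{lifting} assigns heights to the points so that no four lifted points
are coplanar, and so that a point inside a triangle spanned by three others is
lifted below that triangle. Of two crossing segments, one then passes
\emph{above} the other. An edge of a triangulation $T$ is \emph{illegal} if it
can be flipped and passes above the edge that would replace it. Let $I(T)$ be
the set of illegal edges. For the paraboloid, the next lemma is the uniqueness
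of the constrained Delaunay triangulation \cite{LL}.

\begin{lemma}
\label{lemma:cdt}
Fix a lifting. For each plane graph $G$ there is exactly one triangulation $T$
with $I(T)\subseteq G\subseteq T$. Likewise, a simple polygon has exactly one
triangulation without illegal diagonals. It consists of the diagonals that pass
below all diagonals crossing them.
\end{lemma}

\begin{proof}
Flipping an illegal edge lowers the lifted surface. So a triangulation that
contains $G$, and has the least volume under its surface, satisfies
$I(T)\subseteq G$. Conversely, if $I(T)\subseteq G\subseteq T$, the surface is
convex across every interior edge not in $G$. Hence a segment that crosses no
edge of $G$ passes above each edge of $T$ that it crosses. Among such segments,
the edges of $T$ are therefore those that pass below all the others crossing
them. The same argument applies inside a polygon.
\end{proof}

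Define
$$
h_A(y)=\sum_T y^{|I(T)|},\qquad \rho_A(y)=\frac{y\,h_A'(y)}{h_A(y)},
$$
so that $h_A(1)$ is the number of triangulations. For $0<y<1$ we always put
$\lambda=y/(1-y)$. By Lemma \ref{lemma:cdt},
\begin{equation}
\label{eq:Z}
\sum_G\lambda^{|G|}=\sum_T\lambda^{|I(T)|}(1+\lambda)^{m-|I(T)|}
=(1+\lambda)^m\,h_A(y),
\end{equation}
where $G$ runs over all plane graphs on $A$; compare \cite{RaW}. In particular,
$h_A$ is the same for all liftings. Since $\log h_A$ is a convex function of
$\log y$,
\begin{equation}
\label{eq:convex}
\log h_A(y_2)\le \log h_A(y_1)+\rho_A(y_2)\log(y_2/y_1)
\qquad\text{for } 0<y_1\le y_2.
\end{equation}

\begin{lemma}
\label{lemma:flips}
$\rho_A(1)\le v+b/2$.
\end{lemma}

\begin{proof}
A flip exchanges an illegal diagonal with a legal one, so $h_A'(1)$ is the
number of unordered pairs of triangulations related by a flip. The
quadrilateral of a flip has two vertices that are neither leftmost nor
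rightmost in it. Each of them is, in one of the two triangulations, the middle
vertex (by abscissa) of a triangle whose opposite side is the flipped diagonal.
The triangulation and the triangle determine both the flip and the vertex. As a
triangulation has $2v+b-2$ triangles, $2h_A'(1)\le(2v+b-2)\,h_A(1)$.
\end{proof}

From now on $n\ge4$. Let $p\in A$ and let $H$ be a plane graph on
$A\setminus\{p\}$. A point $q$ is \emph{visible} if $pq$ crosses no edge of
$H$. A plane graph $G$ on $A$ is the same as such an $H$ together with any set
of edges from $p$ to visible points. We call these edges \emph{spokes}.

Add all possible spokes to $H$ and complete the result to a triangulation. The
triangles at $p$ form a polygon $Q(H)$, star-shaped from $p$, whose vertices
other than $p$ are the visible points. A \emph{chord} is a diagonal of $Q(H)$
joining two visible points. It neither belongs to $H$ nor crosses it, and the
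part of $Q(H)$ that it separates from $p$ is said to be \emph{behind} it.

The \emph{axis} is the vertical line through $p$, and a segment is
\emph{lateral} if it does not meet the axis. A visible point $q$ is
\emph{forced} if every lateral chord that crosses $pq$ also crosses a spoke of
$G$ other than $pq$. Let $i_p(G)$ and $f_p(G)$ be the numbers of visible and of
forced points.

\begin{lemma}
\label{lemma:euler}
Choose a plane graph $G$ on $A$ with probability proportional to
$\lambda^{|G|}$, and let $\rho=\rho_A(y)$. Then
$$
\sum_{p\in A}\EE\, i_p=2m+2\rho\,\frac{1-y}{y}
\qquad\text{and}\qquad
\sum_{p\in A}\EE\, f_p\le 2m-2\rho .
$$
\end{lemma}

\begin{proof}
Fix any lifting and let $T$ be the triangulation that Lemma \ref{lemma:cdt}
assigns to $G$. By \eqref{eq:Z}, $\EE\,|I(T)|=\rho$ and
$\EE\,|G|=\rho+y(m-\rho)$. A segment belongs to $G$ with probability $y$, given
that it crosses no edge of $G$. So the expected number of segments crossing no
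edge of $G$ is $\EE\,|G|/y$. Each is counted at both ends, which gives the
equation.

For the inequality, give the $j$-th point from the left the height $K^j$, with
$K$ large. A flippable edge is then illegal exactly when it contains the
rightmost vertex of its quadrilateral. Let $q$ be forced for $p$ and lie to its
left, and let $T'$ be the triangulation assigned to $G\cup\{pq\}$. If $pq$ were
illegal in $T'$, then $p$ would be the rightmost vertex of its quadrilateral,
and the other diagonal would be a lateral chord crossing $pq$ and no other
spoke. So $pq$ is legal in $T'$. Hence $T'=T$ and $pq\in T\setminus I(T)$.

Thus there are at most $m-|I(T)|$ such pairs $(p,q)$, and at most $m-\rho$ in
expectation. The mirror-image lifting does the same for the pairs with $q$ to
the right of $p$.
\end{proof}

We now fix $p$, take it as the origin, and use a different lifting of
$A\setminus\{p\}$. Order the points $q$ on each side of the axis by the slope
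of $pq$. Give the $j$-th one, with abscissa $x$, the height
$|x|(1+\varepsilon K^j)$. For $K$ large and then $\varepsilon$ small, and after
a generic perturbation, this is a lifting with two properties:
\begin{itemize}
\item[(a)] A segment that crosses the axis passes above every lateral segment
that it crosses.
\item[(b)] Of two crossing lateral segments, the one containing the last of the
four endpoints passes above the other.
\end{itemize}

A chord is \emph{canonical} if it passes below all chords crossing it. If $p$
is interior, the canonical chords triangulate $Q(H)$, and we call the triangle
containing $p$ the \emph{core}. If $p$ is a boundary point, the \emph{core} is
the region between $p$ and $\conv(A\setminus\{p\})$. No chord enters it, and
the canonical chords triangulate the rest of $Q(H)$.

Every triangle outside the core lies behind one of its sides, its \emph{base}.
The opposite vertex is its \emph{apex}. The triangles behind a canonical chord
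form a binary tree, which we call the \emph{branch} with that base, and whose
nodes we identify with the apexes. A side of $Q(H)$ not containing $p$ is the
base of an empty branch.

A branch is a \emph{spine} if its base crosses the axis, and is \emph{lateral}
otherwise. A non-empty spine consists of an apex, a smaller spine and a lateral
branch. The maximal lateral branches are the \emph{pockets}. The visible points
that are vertices of the core or apexes of spines are the \emph{corners}. In a
lateral branch with base $ac$, where $a<c$, and apex $q$, the subtrees with
bases $aq$ and $qc$ are the \emph{first} and the \emph{second} subtree of $q$.
We need three facts.
\begin{itemize}
\item[(F1)] \emph{If $q$ is a corner, no lateral chord crosses $pq$. So corners
are forced.} This is clear for the core of a boundary point. Any other corner
is an end of a side or canonical chord that crosses the axis. A lateral chord
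crossing $pq$ would cross this segment, which is impossible by (a).
\item[(F2)] \emph{If a spoke goes to the second subtree of $q$, then $q$ is
forced.} A lateral chord that crosses $pq$ but not this spoke would cross the
canonical chord $qc$, and would pass below it by (b).
\item[(F3)] \emph{In a pocket with base $ac$, $a<c$, every chord from $a$ to a
node $q$ is canonical.} A chord crossing $aq$ has one end between $a$ and $q$.
By (F1), its other end is across the axis or comes after $q$. So it passes
above $aq$, by (a) or (b).
\end{itemize}
Adding chords to $H$ only removes chords from $Q(H)$, so the points shown to be
forced in (F1) and (F2) remain so as long as they are visible.

In a non-empty pocket with base $ac$, start at the apex and keep moving to the
first subtree. Let $q_1<\dots<q_k$ be the nodes met, $q_k$ being the apex. By
(F3), these are the nodes joined to $a$ by a chord or a side. The pocket is
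\emph{good} if $k\ge2$ and all of $q_1c,\dots,q_{k-1}c$ are chords. We call
these the \emph{extra} chords. Among the canonical chords, $q_jc$ crosses just
$aq_{j+1},\dots,aq_k$.

Call $H$ \emph{open} if no edge $e\in H$ is a canonical chord of
$Q(H\setminus\{e\})$. The \emph{class} of an open graph consists of the plane
graphs obtained from it by adding canonical chords and extra chords of good
pockets.

\begin{lemma}
\label{lemma:classes}
There is a set of open graphs whose classes partition the plane graphs on
$A\setminus\{p\}$.
\end{lemma}

\begin{proof}
We first show that every $H$ is uniquely of the form $H^\circ\cup S$, with
$H^\circ$ open and $S$ a set of canonical chords of $Q(H^\circ)$. Adding
canonical chords cuts $Q$ down to the piece containing $p$, and the canonical
chords of this piece are the old ones that are still chords. So we obtain such
an $H^\circ$ by deleting, as long as possible, an edge $e$ that is a canonical
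chord of $Q(H\setminus\{e\})$.

Such an edge is a side of $Q(H)$. By Lemma \ref{lemma:cdt}, whether a side can
be deleted depends only on the polygon that its removal uncovers and on the
triangle, or core, in front of it. Hence, whenever $H=H^\circ\cup S$ as above,
the sides that can be deleted are exactly those in $S$, and there is one unless
$S$ is empty. This proves uniqueness.

Now let $H$ be open, and consider a non-empty pocket in which $q_kc$ is an edge
of $H$ whose removal uncovers new points. Put $H'=(H\setminus\{q_kc\})^\circ$.
The base $ac$ remains canonical, by (a) or because it bounds the core of a
boundary point. The segment $aq_k$ remains a side or, by (F3), a canonical
chord. So the canonical triangles change only inside the triangle $aq_kc$ and
behind $q_kc$.

No old side other than $q_kc$ becomes deletable. Indeed, the triangle in front
of it is unchanged, except possibly for $aq_1$, and by (F3) that side is
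deletable exactly when it hides a point. Also, $q_k$ is not the apex of the new
pocket, since $H$ is open. If the new pocket is good, we say that $H$
\emph{widens} to $H'$. In that case $q_kc$ is an extra chord for $H'$, and the
class of $H$ is contained in that of $H'$.

Each pocket admits at most one widening, and widenings in different pockets do
not interfere. So every open graph leads to a unique one that cannot be
widened. We take the classes of the latter graphs. By the above, they cover all
plane graphs.

It remains to see that if $H_0$ cannot be widened and $H$ lies in its class,
then $H^\circ$ leads to $H_0$. In each pocket where extra chords were added,
keep the first one, $q_jc$, and the added edges behind it. Delete all other
added edges. In the resulting graph, $q_jc$ is not deletable by (F3), and the
other sides are not deletable by the argument just given. So this graph is
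$H^\circ$. Successive widenings remove the extra chords one at a time, the
pockets staying good, and end at $H_0$.
\end{proof}

Fix one of these classes, with the branches of its open graph, and choose a
member $H$ with probability proportional to $\lambda^{|H|}$. The choices in
disjoint branches are independent, and a canonical chord not crossed by an
extra chord is present with probability $y$.

Fix also $\beta,\gamma>0$, and ignore the extra chords for the moment. Consider
a branch $t$ whose base is not hidden. A \emph{state} of $t$ is a choice of its
chords, base included, and of spokes to its visible nodes. The \emph{weight} of
the state is the probability of the choice of chords, times $\lambda$ for each
spoke. Its \emph{cost} is $\beta$ for each visible node, plus $\gamma$ for each
visible node that is a corner or has a spoke into its second subtree. By (F1)
and (F2), $\gamma$ is paid only for forced points.

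Let $B$ be the total weight of the states, let $\varphi$ be their weighted mean
cost, and put $\Phi=B\varphi$. An empty branch has $B=1$ and $\Phi=0$. Since
$(1-y)(1+\lambda)=1$, a branch with first and second subtrees $t'$, $t''$ has
\begin{equation}
\label{eq:rec}
B=y+B'B'',\qquad
\Phi=B'B''\bigl(\beta+\gamma\theta+\varphi'+\varphi''\bigr).
\end{equation}
Here $\theta=1-1/B''$ for a lateral branch, because the states of $t''$ without
spokes have total weight $1$. For a spine, $\theta=1$.

For a whole pocket with tree $t$ and $k\ge 2$, we make one of two corrections.

\emph{If the pocket is not good, we add $\gamma y$ to $\Phi$.} To justify this,
take the largest $j\le k$ such that $q_{j-1}c$ is not a chord. The nodes
between $q_{j-1}$ and $c$ lie on or behind the broken line $q_{j-1}q_jc$, so
$q_j$ must lie in front of the segment $q_{j-1}c$.

Consider the states that have the spoke $pq_{j-1}$, any spokes to
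$q_j,\dots,q_k$, and no other spoke. They require the $k-j+2$ chords
$aq_j,\dots,aq_k,ac$ to be absent, so their total weight is
$(1-y)^{k-j+2}\lambda(1+\lambda)^{k-j+1}=y$. In them nothing has been paid for
$q_j$ being forced, yet it is forced. Indeed, a lateral chord that crosses
$pq_j$ and no other spoke would, by (F1) applied to $c$, have both ends on or
behind the broken line. But the region behind that line is convex.

\emph{If the pocket is good, we take the extra chords into account.} Suppose
that the first extra chord present is $q_jc$. The pocket then behaves as the
tree $t_j$ that has apex $q_j$, the same first subtree as $q_j$ has in $t$, and
an empty second subtree. In this event, the $k-1$ optional chords
$aq_2,\dots,aq_k$ are replaced by one compulsory chord and the $k-2$ optional
ones $aq_2,\dots,aq_j,q_{j+1}c,\dots,q_{k-1}c$. So this event is $y$ times as
likely as having no extra chord. The pair $(B,\Phi)$ of the pocket is therefore
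the mean of those of $t_1,\dots,t_{k-1},t$, with weights $y,\dots,y,1$.

The values of pockets always include these corrections, also when they are used
in \eqref{eq:rec} to compute the values of spines.

\begin{lemma}
\label{lemma:branch}
Let $(y,\alpha,\beta,\gamma)$ be either
$$
(1/2,\ 0.243,\ 0.349,\ 0.349)\qquad\text{or}\qquad
(3/4,\ 0.48,\ 0.391,\ 0.695).
$$
Then $\log B\le\varphi+\alpha$ for every pocket, and $\log B\le\varphi$ for
every spine.
\end{lemma}

\begin{proof}
We show that every pocket satisfies $\Phi\ge F_1(B)$ and $\Phi\ge F_2(B)$,
where
$$
F_1(B)=B\log B-\alpha B,\qquad F_2(B)=(B+y)\log(B+y)-(\beta+\gamma)B .
$$
The first inequality is the claim for pockets. The second gives the claim for
spines by induction, as follows. The function $g(z)=(1+y/z)\log(z+y)-\log z$ is
decreasing, since its derivative is $-yz^{-2}\log(z+y)$. If a spine consists of
an apex, a pocket $t'$ and a spine $t''$, and $z=B'B''$, then
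$$
\Phi\ \ge\ z\bigl(g(B')+\log B'+\log B''\bigr)\ \ge\ z\bigl(g(z)+\log z\bigr)
=B\log B .
$$

\emph{Step 1: lateral trees without corrections.} A tree with $N$ nodes has
$B\ge1+Ny$. Put $D=\log B-\varphi$ and $E=D-\gamma(1-1/B)$. Then
\eqref{eq:rec} becomes
$$
D=\Lambda(B'B'',\,D'+E''),\qquad
\Lambda(z,d)=\log(z+y)-\frac{z}{z+y}\,(\log z+\beta-d).
$$
The function $\Lambda$ increases with $d$, and decreases with $z$ when
$\log z+\beta\ge d$. We claim that $D\le\delta_{\min(N,5)}$ and
$E\le\eta_{\min(N,2)}$, with the constants in Table \ref{table:D}.

\begin{table}[ht]
\begin{tabular}{|l|cccccc|}
\hline
$y=1/2$ & $l=0$ & $1$ & $2$ & $3$ & $4$ & $5$\\
\hline
$\delta_l$ & 0 & .1728 & .2569 & .2881 & .2843 & .2768\\
\hline
$r=0$, $\eta_0=0$     & .1728 & .2569 & .2881 & .2843 & .2557 & .2270\\
$r=1$, $\eta_1=.0565$ & .1697 & .2502 & .2806 & .2768 & .2484 & .2209\\
$r=2$, $\eta_2=.0824$ & .1485 & .2307 & .2632 & .2612 & .2343 & .2083\\
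\hline\hline
$y=3/4$ & $l=0$ & $1$ & $2$ & $3$ & $4$ & $5$\\
\hline
$\delta_l$ & 0 & .3362 & .4862 & .5471 & .5555 & .5293\\
\hline
$r=0$, $\eta_0=0$     & .3362 & .4862 & .5471 & .5555 & .5293 & .4786\\
$r=1$, $\eta_1=.0384$ & .2778 & .4261 & .4883 & .4983 & .4734 & .4238\\
$r=2$, $\eta_2=.0692$ & .2263 & .3866 & .4565 & .4716 & .4504 & .4035\\
\hline
\end{tabular}
\medskip
\caption{The values $\Lambda\bigl((1+ly)(1+ry),\,\delta_l+\eta_r\bigr)$,
rounded up.}
\label{table:D}
\end{table}

Suppose that the two subtrees have $N'$ and $N''$ nodes. The monotonicity
condition holds at every entry of the table. So, by induction, $D$ is at most
the entry with $l=\min(N',5)$ and $r=\min(N'',2)$. This entry is at most
$\delta_{\min(N,5)}$. The bound on $E$ follows from
$E\le\delta_{\min(N,5)}-\gamma Ny/(1+Ny)$.

Define the \emph{excess} of a tree as $X=F_1(B)-\Phi=B(D-\alpha)$. It is not
positive if the tree's entry is below $\alpha$. At each of the other entries,
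$(z+y)(\Lambda(z,d)-\alpha)$ decreases from there on as $z$ grows, because its
derivative $\log(1+y/z)+d-\beta-\alpha$ is negative. Hence $X\le\xi_N$, where:
$$
\begin{array}{|c|cccccc|}
\hline
N & 1 & 2 & 3 & 4 & 5 & \ge6\\
\hline
\xi_N\text{ for }y=1/2 & -.105 & .028 & .113 & .132 & .144 & .101\\
\xi_N\text{ for }y=3/4 & -.251 & .016 & .219 & .302 & .235 & 0\\
\hline
\end{array}
$$
Moreover, $X\le0$ if the first subtree is empty, and also if $N\ge6$ and the
second subtree is empty.

\emph{Step 2: pockets with at most two nodes.} Their pair $(B,\Phi)$ is one of
$$
(1,0),\qquad(1+y,\ \beta),\qquad
\Bigl(\frac{1+3y+y^2}{1+y},\ 2\beta\Bigr),\qquad
\bigl(1+2y,\ (2+y)\beta+\gamma y\bigr).
$$
Both inequalities follow by substitution. The closest cases are
$F_2(11/6)<0.6974$ for $y=1/2$, and $F_2(7/4)<0.3903$ and $F_2(61/28)<0.7809$
for $y=3/4$.

\emph{Step 3: pockets whose tree $t$ has $N\ge3$ nodes.} Here
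$B\ge B^*=(1+5y+3y^2)/(1+2y)$. Indeed, $B^*$ is the mean of $1+y$, $1+2y$ and
$1+3y$ with weights $y,y,1$, and it lies between the last two. We have
$g(B^*)<0.439$ for $y=1/2$ and $g(B^*)<0.6056$ for $y=3/4$. So
$$
F_2(B)-F_1(B)=B\bigl(g(B)+\alpha-\beta-\gamma\bigr)<0,
$$
and only $\Phi\ge F_1(B)$ has to be proved.

If $k=1$, the first subtree is empty and $X\le0$. If $k\ge2$ and the pocket is
not good, the correction suffices, because every $\xi_N$ is less than
$\gamma y$.

Suppose that the pocket is good. The trees $t_1,\dots,t_{k-1}$ have empty
second subtrees. Their numbers of nodes increase strictly, starting from $1$,
and are less than $N$. So the weighted sum of the excesses is at most
$$
\sigma_N=\xi_N+y\,(\xi_1+\dots+\xi_{\min(N-1,5)}).
$$
On the other hand, $F_1$ is convex. Apply Jensen's inequality first to the two
terms $t_1$ and $t$, and then to the whole mean. This gives
$$
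y\sum_{j<k}F_1(B(t_j))+F_1(B(t))\ \ge\
\bigl(1+(k-1)y\bigr)F_1(B)+\Gamma(B(t)),
$$
where $B$ is the value for the pocket and
$$
\Gamma(z)=yF_1(1+y)+F_1(z)-(1+y)\,F_1\Bigl(y+\frac{z}{1+y}\Bigr)
$$
is increasing for $z\ge1+y$. So it suffices that $\sigma_N\le\Gamma(1+Ny)$, and
this is shown by the following values.
$$
\begin{array}{|ll|cccc|}
\hline
 & N & 3 & 4 & 5 & \ge6\\
\hline
y=1/2: & \sigma_N\le & .075 & .150 & .228 & .257\\
       & \Gamma(1+Ny)\ge & .081 & .163 & .262 & .262\\
\hline
y=3/4: & \sigma_N\le & .043 & .290 & .450 & .391\\
       & \Gamma(1+Ny)\ge & .193 & .380 & .602 & .602\\
\hline
\end{array}
$$
\end{proof}

\begin{lemma}
\label{lemma:delete}
For either choice of parameters in Lemma \ref{lemma:branch},
$$
\sum_{p\in A}\log\frac{h_A(y)}{h_{A\setminus\{p\}}(y)}\ \le\
\alpha v+(\beta+\gamma)(3v+2b)
-2\rho_A(y)\Bigl(\gamma-\beta\,\frac{1-y}{y}\Bigr).
$$
\end{lemma}

\begin{proof}
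Fix $p$, and let $\kappa$ be the number of vertices of the core other than $p$.
If $p$ is interior, $\kappa=3$. If it is a boundary point, $\kappa-2$ interior
points become boundary points when it is deleted. In both cases $m$ drops by
$\kappa$.

For each class $\mathcal C$ of Lemma \ref{lemma:classes}, let $w_{\mathcal C}$
be its share of the total weight $\sum_H\lambda^{|H|}$. Let $B_{\mathcal C}$ be
the product of the values $B$ of the branches attached to its core. Adding
spokes in all possible ways and using \eqref{eq:Z}, we get
$$
\frac{h_A(y)}{h_{A\setminus\{p\}}(y)}
=\sum_{\mathcal C}w_{\mathcal C}B_{\mathcal C}.
$$
For the random graph $G$ of Lemma \ref{lemma:euler}, the class of $G-p$ is
$\mathcal C$ with probability proportional to $w_{\mathcal C}B_{\mathcal C}$.
So the ratio above equals $1/\EE(1/B_{\mathcal C})$, and by Jensen's inequality
its logarithm is at most $\EE\log B_{\mathcal C}$.

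Given the class, the states of the branches are distributed according to their
weights. Their total cost is at most $\beta(i_p-\kappa)+\gamma(f_p-\kappa)$,
since the vertices of the core are visible and forced. By Lemma
\ref{lemma:branch},
$$
\log\frac{h_A(y)}{h_{A\setminus\{p\}}(y)}\le
\alpha s+\beta\,\EE\,i_p+\gamma\,\EE\,f_p-(\beta+\gamma)\kappa,
$$
where $s$ is the number of pockets attached to the core.

If $p$ is interior, two sides of the core cross the axis, so $s=1$. If $p$ is a
boundary point, the core carries $\kappa-1$ branches, and one of them is a
spine unless $p$ is the leftmost or the rightmost point of $A$. Since
$\alpha\le\beta+\gamma$, the sum of $\alpha s-(\beta+\gamma)\kappa$ over all
$p$ is at most $\alpha(v+2)-(\beta+\gamma)(3v+2b)$. Now add up and apply Lemma
\ref{lemma:euler}, with $2m=6v+4b-6$. We obtain the claimed bound plus the
negative constant $2\alpha-6(\beta+\gamma)$.
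\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove by induction on $n$ that
\begin{align}
\log h_A(1/2)&\le 2.337\,v+1.396\,b, \label{eq:half}\\
\log h_A(3/4)&\le 2.7073\,v+1.603\,b. \label{eq:three}
\end{align}
For $n=3$ we have $h_A=1$, and both hold.

Let $n\ge4$, and let $L$ be either right-hand side. In $L$, the coefficient of
$v$ exceeds that of $b$. So deleting a point lowers $L$ by at least the
coefficient that corresponds to that point, even when interior points become
boundary points. By the inductive hypothesis,
$\sum_p\log h_{A\setminus\{p\}}(y)\le(n-1)L$. Consequently, $\log h_A(y)\le L$
whenever the bound of Lemma \ref{lemma:delete} is at most $L$.

For $y=1/2$ the coefficient of $\rho_A$ in that bound vanishes, and the bound
is exactly $2.337\,v+1.396\,b$. This proves \eqref{eq:half}.

For $y=3/4$ the bound is at most $3.738\,v+2.172\,b-1.129\,\rho_A(3/4)$. If
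$$
\rho_A(3/4)\ge0.913\,v+0.51\,b,
$$
this is at most $2.7073\,v+1.603\,b$, as required. Otherwise, \eqref{eq:convex}
and \eqref{eq:half} give
$$
\log h_A(3/4)\le2.337\,v+1.396\,b+(0.913\,v+0.51\,b)\log\tfrac32
\le2.7073\,v+1.603\,b .
$$
This proves \eqref{eq:three}. Finally, by \eqref{eq:convex} and Lemma
\ref{lemma:flips},
$$
\log h_A(1)\le2.7073\,v+1.603\,b+(v+b/2)\log\tfrac43\le2.995\,v+1.747\,b,
$$
and $2.995<\log20$, $1.747<\log6$.
\end{proof}

\begin{remark}\rm
If triangulations may leave interior points unused, we can sum Theorem
\ref{thm:main} over the subsets of interior points, as in \cite{SaSe}. The
resulting bound is $\sum_i\binom vi20^i\,6^b=21^v\,6^b$.
\end{remark}

\section{Triangulations and other plane graphs. Known bounds}
\label{sec:review}

Let $T(n)$ and $t(n)$ be the largest and the smallest number of triangulations
of $n$ points in general position. The present bounds are
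\begin{align*}
\Omega(2.631^n)&\le t(n)\le\bigO(12^{n/2}),\\
\Omega(9.08^n)&\le T(n)\le20^n .
\end{align*}
Those for $t(n)$ are from \cite{AAH} and \cite{HN}. The lower bound for $T(n)$
is given by the Koch chains of Rutschmann and Wettstein \cite{RuW}.

Bounds for other kinds of plane graphs are usually deduced from a bound for
$T(n)$. Inequality \eqref{eq:half} gives some of them directly.

\begin{corollary}
\label{cor:graphs}
A set of $n$ points in general position has at most $83^n$ plane graphs and at
most $70^n$ plane forests.
\end{corollary}

\begin{proof}
By \eqref{eq:half}, $h_A(1/2)\le10.36^n$, and $m\le 3n$. Taking $\lambda=1$ in
\eqref{eq:Z}, there are $2^mh_A(1/2)\le83^n$ plane graphs. A forest has fewer
than $n$ edges. So, taking $\lambda=1/2$, the number of forests is at most
$$
2^n(3/2)^mh_A(1/3)\le6.75^n\,h_A(1/2)\le70^n .\qedhere
$$
\end{proof}

The largest number of plane spanning cycles is $\bigO(1.8181^n\,T(n))$, by
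\cite{SSW}. Altogether, the bases of the upper bounds change as follows.

\begin{center}
\begin{tabular}{|l|l|c|}
\hline
 & previous & this paper\\
\hline
triangulations  & $27.28$ \cite{GSS}   & $20$\\
plane graphs    & $162.23$ \cite{GSS}  & $83$\\
forests         & $145.948$ \cite{GSS} & $70$\\
spanning trees  & $88.77$ \cite{MSTW}  & $70$\\
spanning cycles & $49.585$ \cite{GSS}  & $36.37$\\
\hline
\end{tabular}
\end{center}

\medskip
The growth rate of $T(n)$ remains open, and we have no reason to think that it
is $20$. A natural next target is $16^n$. Since
$\log h_A(1)=\int_0^1\rho_A(y)\,dy/y$, this bound would follow from
$$
\rho_A(y)\le\frac{2n\sqrt y}{1+\sqrt y}\qquad(0<y\le1).
$$
Lemma \ref{lemma:flips} gives this inequality at $y=1$. We have been unable to
prove or disprove it for all $y$.

\end{document}
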